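# Polynomial threshold functions can be tested with poly(1/ε) queries

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every fixed $d$, the distance from an arbitrary function to the degree-$d$ polynomial threshold functions can be estimated to within $\varepsilon$ with $\mathrm{poly}(1/\varepsilon)$ non-adaptive queries, independently of the dimension. This holds on the Boolean cube, in Gaussian space, and under an unknown Gaussian distribution. For intersections, or any other fixed Boolean combination, of $r$ such functions, $\mathrm{poly}(r/\varepsilon)$ queries suffice. We also give a $\mathrm{poly}(1/\varepsilon)$-query tester with one-sided error for a single polynomial threshold function.

## 1. Introduction

Fleming and Yoshida [FY] showed that linear functions on $\mathbb R^n$ can be tested, under an unknown distribution, with a number of queries independent of $n$. Arora et al. [ABFKY] extended this to polynomials of degree $d$. These testers check algebraic identities among the values of the function. No such identities are available when the oracle reveals only the *sign* of the polynomial, as a classifier does. We solve low-degree testing in that setting, with any amount of adversarial noise.

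Let $\Omega$ be either $\{\pm1\}^n$ with the uniform measure or $\mathbb R^n$ with the standard Gaussian measure. A *degree-$d$ polynomial threshold function* (PTF) is $\operatorname{sgn}p$ with $\deg p\le d$, where $\operatorname{sgn}0=1$. For a nonempty set $\mathfrak F$ of functions $\{\pm1\}^r\to\{\pm1\}$, put
$$\mathcal C=\{\Phi(\operatorname{sgn}p_1,\dots,\operatorname{sgn}p_r):\ \Phi\in\mathfrak F,\ \deg p_t\le d\},\qquad \operatorname{dist}(f,\mathcal C)=\inf_{g\in\mathcal C}\Pr[f\ne g].$$

### Previous results

- **Halfspaces.** Matulef, O'Donnell, Rubinfeld and Servedio [MORS] test the case $d=r=1$ with $\mathrm{poly}(1/\varepsilon)$ queries on both spaces. Their testers have two-sided error and do not estimate the distance.
- **Distance estimation.** De, Mossel and Neeman [DMN] estimate the distance to functions of $r$ halfspaces in Gaussian space. For intersections their bound is $r^{\mathrm{poly}((\log r)/\varepsilon)}$, which is exponential in $1/\varepsilon$.
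- **Higher degree.** Learning gives a tester with $\tilde O(n^d/\varepsilon)$ queries. To our knowledge, no bound independent of $n$ was known on either space, even for $d=2$ and even without distance estimation. We also know of no such bound on the cube for testing intersections of two halfspaces, or for estimating the distance to one halfspace.

### New results

Throughout, $d$ is fixed and "poly" denotes a polynomial depending only on $d$.

**Theorem 1.** On either space there is a non-adaptive algorithm that makes $\mathrm{poly}(r,\log|\mathfrak F|,1/\varepsilon)$ queries to an arbitrary measurable $f:\Omega\to\{\pm1\}$ and, with probability at least $0.9$, outputs $\operatorname{dist}(f,\mathcal C)\pm\varepsilon$.

In particular, degree-$d$ PTFs need $\mathrm{poly}(1/\varepsilon)$ queries, and intersections of $r$ halfspaces need $\mathrm{poly}(r/\varepsilon)$.

**Corollary 2.** The same holds on $\mathbb R^n$ under a Gaussian distribution with arbitrary unknown mean and covariance, given $\mathrm{poly}(r,\log|\mathfrak F|,1/\varepsilon)$ samples from it.

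Even for halfspaces, Corollary 2 needs both the queries and some assumption on the distribution. Fully distribution-free testing requires $\tilde\Omega(n)$ queries [CP]. Testing from labelled samples of an unknown Gaussian requires $\Omega(n^{2/3})$ samples [CFHS].

**Theorem 3.** On either space there is a non-adaptive tester with $\mathrm{poly}(1/\varepsilon)$ queries that always accepts degree-$d$ PTFs, and rejects with probability at least $2/3$ every function at distance more than $\varepsilon$ from them.

We count only queries and do not optimize the exponents. The algorithm of Theorem 1 ends with an exhaustive search.

### Method

Split the input into $k=\mathrm{poly}(r/\varepsilon)$ independent blocks. Relax "polynomial of degree $d$" to "sum of bounded terms, each an *arbitrary* function of at most $d$ blocks". There are three ingredients.

1. The optimum of the relaxed problem can be estimated from polynomially many samples of each block (Section 3).
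2. The relaxation contains a good approximation to every true solution. On the cube this needs a new regularity lemma (Section 4).
3. Every relaxed solution can be rounded to a true polynomial. We keep its linear dependence on each block and move the rest onto independent random variables (Section 5).

Step 1 extends the sampling theorem of Alon, Fernandez de la Vega, Kannan and Karpinski [AFKK] to variables indexed by $d$-tuples. Its proof is a finite Aldous–Hoover argument that uses conditioning as in correlation rounding [RT]. Related results for dense graphs and hypergraphs, which we do not use, include [KM] and the recent polynomial reduction from estimation to testing by Carenini and Seth [CS]. Step 2 replaces the decision tree in the regularity lemma of [DSTW] by one fixed set of polynomially many variables. Step 3 is a Lindeberg argument in the style of [MOO].

Theorem 3 has a separate proof by convex duality. It uses random restrictions like those in [BSS] and [GKR]. It avoids the robust Chow theorem of [DK], whose bounds are of Ackermann type.

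## 2. Standard facts

We write $A\lesssim B$ for $A\le C_dB$. The $L^2$ norm is $\|\cdot\|$ and the Euclidean norm is $|\cdot|$. Degrees and homogeneous parts refer to the Walsh or Hermite expansion. On the cube, $\operatorname{Inf}_i(p)=\sum_{T\ni i}\hat p(T)^2$. Below, $p$ has degree at most $d$.

**(F1) Hypercontractivity** [O]. For $s\ge2$, $\|p\|_s\le(s-1)^{d/2}\|p\|$. By Minkowski's inequality this also holds for vector-valued $p$. Also $\|p\|\le3^d\|p\|_1$.

**(F2)** [O]. If $a:\{\pm1\}^m\to[0,1]$ and $u,u'$ are $\rho$-correlated with $|\rho|\le1/3$, then $\mathbb E\,a(u)a(u')\le\|a\|_{4/3}^2\le(\mathbb Ea)^{3/2}$.

**(F3) Carbery–Wright** [CW]. In Gaussian space, if $\|p\|=1$ then $\Pr[|p|\le\delta]\lesssim\delta^{1/d}$.

**(F4) Invariance** [MOO, O]. For multilinear $p$ and smooth $\varphi$, the values of $\mathbb E\varphi(p)$ on the two spaces differ by $\lesssim\|\varphi''''\|_\infty\sum_i\operatorname{Inf}_i(p)^2$. Taking $\varphi$ to be a bump function and using (F3) gives, on the cube and for $\|p\|=1$,
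$$\Pr[|p|\le\delta]\lesssim\delta^{1/d}+\delta^{-4}\sum_i\operatorname{Inf}_i(p)^2.\tag{1}$$

**(F5) Noise sensitivity** [K11, K14]. On either space, if $g$ is a degree-$d$ PTF and $x,x'$ are $(1-\gamma)$-correlated, then $\Pr[g(x)\ne g(x')]\lesssim\gamma^{1/3}$. Hence $\|g^{>D}\|^2\lesssim D^{-1/3}$.

**(F6)** A family of $s$ linear forms on $\mathbb R^D$ has at most $(2s+1)^D$ sign patterns in $\{-,0,+\}^s$.

## 3. A sampling theorem

Let $k\ge d$, and let $\mathcal S$ be the family of subsets of $[k]$ of size at most $d$, including $\emptyset$. Let $\omega_1,\dots,\omega_k$ be independent random vectors. Let $\Sigma$ be an alphabet of size at most $2^b$, where $b\ge1$. For a payoff $\Psi(\omega,T)\in[0,1]$, with $T\in\Sigma^{\mathcal S}$, define
$$\mathrm{val}=\sup_\psi\ \mathbb E\,\Psi\big(\omega,(\psi_S(\omega_S))_{S\in\mathcal S}\big).$$
Each $\psi_S$ ranges over all measurable $\Sigma$-valued functions of $\omega_S=(\omega_j)_{j\in S}$.

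Draw $L$ independent copies $\omega_{j,1},\dots,\omega_{j,L}$ of each $\omega_j$. A *table* is a family of maps $t_S:[L]^S\to\Sigma$. Define the random variable
$$\mathrm{val}_L=\max_{\text{tables }t}\ \mathbb E_{l\in[L]^k}\,\Psi\big((\omega_{j,l_j})_j,(t_S(l_S))_S\big).$$

**Proposition 4.** If $L\ge\mathrm{poly}(k,b,1/\eta)$, then $\mathbb E|\mathrm{val}_L-\mathrm{val}|\le\eta$.

The difficulty is that an entry of the best table may depend on all the samples. The next lemma shows that this dependence is invisible on a random small set of indices.

Let $V,g_1,\dots,g_L$ be independent random vectors. Let $T_R$, for $R\subseteq[L]$ with $|R|\le d$, be arbitrary random variables on the same probability space, each with at most $2^b$ values. For $I\subseteq[L]$, a *local law* is the law of
$$\big(V,\ g_I,\ (\varphi_R(U,V,g_R))_{R\subseteq I}\big)$$
for some functions $\varphi_R$ and some $U$ independent of $(V,g_I)$. Let $\Delta(I)$ be the infimum of the total variation distances between the law of $(V,g_I,(T_R)_{R\subseteq I})$ and local laws.

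**Lemma 5.** If $L\ge\mathrm{poly}(k,b,1/\eta)$ and $I$ is a uniformly random $k$-set, then $\mathbb E_I\Delta(I)\le\eta$.

*Proof.* We induct on $d$, starting from $0$, and use Pinsker's inequality $\mathrm{TV}^2\le\mathrm{KL}$.

Let $d=0$. Choose $\lfloor L/k\rfloor$ disjoint $k$-sets at random. The corresponding tuples $g_I$ are independent given $V$. So their mutual informations with $T_\emptyset$, given $V$, sum to at most $b$, and their average is at most $b/\lfloor L/k\rfloor$. This mutual information is the KL divergence between the true law and the local law that draws $T_\emptyset$ from its conditional distribution given $V$. The base case follows.

Let $d\ge1$. For disjoint $S,J\subseteq[L]$ with $|S|=d$, put
$$\mathcal D(S,J)=\big(V,\ g_{S\cup J},\ (T_R)_{R\subseteq S\cup J,\ R\ne S}\big).$$
Let $G(t)$ be the average of the conditional entropy $\operatorname{Ent}(T_S\mid\mathcal D(S,J))$ over all such pairs with $|J|=t$. It is non-increasing in $t$ and lies in $[0,b]$. With $M=\lceil4k^db/\eta^2\rceil$, there is therefore some $t\le Mk$ with $G(t)-G(t+k)\le b/M$.

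Choose disjoint random sets $J,I$ of sizes $t,k$. Put $V'=(V,g_J)$. For $R\subseteq[L]\setminus J$ with $|R|\le d-1$, put
$$T'_R=(T_{R\cup Q})_{Q\subseteq J,\ |R\cup Q|\le d}.$$
This has at most $b(t+1)^d$ bits. Let $Z=(V',g_I,(T'_R)_{R\subseteq I})$. For a $d$-set $S\subseteq I$,
$$\mathcal D(S,J)\ \text{ is the same data as }\ \big(V',g_S,(T'_R)_{R\subsetneq S}\big).\tag{2}$$

Consider the following procedure. Given $Z$, draw each $T_S$ with $S\subseteq I$ and $|S|=d$ independently, from its conditional law given $\mathcal D(S,J)$. List these sets as $S_1,S_2,\dots$. By the chain rule, the KL divergence between the true law and the law so produced is
$$\sum_i\Big[\operatorname{Ent}(T_{S_i}\mid\mathcal D(S_i,J))-\operatorname{Ent}(T_{S_i}\mid Z,T_{S_1},\dots,T_{S_{i-1}})\Big].$$
The conditioning in the second term is a function of $\mathcal D(S_i,J\cup(I\setminus S_i))$. So the average divergence is at most $k^d(G(t)-G(t+k-d))\le\eta^2/4$. The average total variation distance is then at most $\eta/2$.

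For each $J$, apply the induction hypothesis to $V'$, $(g_l)_{l\notin J}$ and $T'$, with error $\eta/2$. This replaces the law of $Z$ by a local law. Running the procedure on both laws does not increase their distance. By (2), every resulting $T_S$ is a function of $V'$, $g_S$ and independent randomness. For $|R|<d$, the variable $T_R$ is a component of $T'_R$. Finally, $g_J$ is independent of $(V,g_I)$, so it can be absorbed into $U$.

The resulting law is local and has average error at most $\eta$. Each of the $d$ rounds increases the parameters polynomially. ∎

*Proof of Proposition 4.* Put $g_l=(\omega_{j,l})_{j\le k}$. Choose an optimal table measurably as a function of the samples. For $R\subseteq[L]$, let $T_R$ list the entries $t_S(l_S)$ over all $S\in\mathcal S$ and all bijections $l_S:S\to R$. It has at most $k^db$ bits. Apply Lemma 5 with trivial $V$ and error $\eta'$.

A random $l\in[L]^k$ has distinct entries except with probability at most $k^2/L$. Fix such an $l$, with image $I$. The payoff at $l$ is a function of $(g_I,(T_R)_{R\subseteq I})$. Under a local law, condition on $U$ and on all $\omega_{i,l_j}$ with $i\ne j$. The label of $S$ then depends only on $(\omega_{j,l_j})_{j\in S}$, so the expected payoff is at most $\mathrm{val}$. Hence
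$$\mathbb E\,\mathrm{val}_L\le\mathrm{val}+\eta'+k^2/L.$$

Conversely, fix $\psi$ of value at least $\mathrm{val}-\eta'$, and evaluate it on the samples to get a table. The average payoff of this table has mean equal to the value of $\psi$. Its variance is at most $k/L$, because two grid points that differ in every coordinate give independent payoffs. Thus $\mathbb E(\mathrm{val}-\mathrm{val}_L)_+\le\eta'+\sqrt{k/L}$. The two bounds, with $\eta'=\eta/6$, prove the claim. ∎

## 4. A regularity lemma with a fixed set of variables

This section concerns the cube. For $H\subseteq[n]$ and $u\in\{\pm1\}^H$, let $p_u$ be the restriction of $p$ to $x_H=u$. For $i\notin H$, put
$$a_i(u)=\operatorname{Inf}_i(p_u)/\|p_u\|^2,$$
with $a_i(u)=0$ if $p_u=0$. Then $0\le a_i\le1$ and $\sum_ia_i\le d$.

A variable could have small average influence and still dominate some rare restrictions, with different variables dominating different restrictions. The next lemma rules this out.

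**Lemma 6.** Let $\deg p\le d$ and $0<\gamma<1/2$. If $\mathbb E_ua_i(u)\le\gamma$ for all $i$ in a set $Y$ disjoint from $H$, then $\mathbb E_u\sum_{i\in Y}a_i(u)^2\lesssim\gamma^{1/5}$.

*Proof.* Let $\ell=\lceil9\ln(1/\gamma)\rceil$. Choose uniform $\sigma\in\{\pm1\}^H$ and $h:H\to[\ell]$, and define $\pi(v)_j=\sigma_jv_{h(j)}$ for $v\in\{\pm1\}^\ell$. For $i\in Y$ put $\bar a_i=\mathbb E_va_i(\pi v)$ and $M_i=\max_va_i(\pi v)$.

The polynomials $p_{\pi v}$ span a space of dimension at most $(\ell+1)^d$. Let $(e_s)$ be an orthonormal basis of it. Since $\operatorname{Inf}_i$ is a positive semidefinite quadratic form, $M_i\le\sum_s\operatorname{Inf}_i(e_s)$. Therefore $\sum_iM_i^2\le\sum_iM_i\le d(\ell+1)^d$.

For fixed $v,v'$, the pair $(\pi v,\pi v')$ is $\rho$-correlated with $\rho=\langle v,v'\rangle/\ell$. For independent uniform $v,v'$, we have $|\rho|>1/3$ with probability at most $2e^{-\ell/18}\le2\sqrt\gamma$. By (F2),
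$$\mathbb E_\pi\sum_{i\in Y}\bar a_i^2\le2d\sqrt\gamma+\sum_{i\in Y}(\mathbb Ea_i)^{3/2}\le3d\sqrt\gamma.$$
By Cauchy–Schwarz,
$$\mathbb E_u\sum_{i\in Y}a_i^2\le\mathbb E_\pi\sum_{i\in Y}\bar a_iM_i\lesssim\gamma^{1/4}(\ell+1)^{d/2}\lesssim\gamma^{1/5}.\qquad∎$$

**Lemma 7.** For all $r$ and $\varepsilon$ there are $m,1/\delta\le\mathrm{poly}(r,1/\varepsilon)$ with the following property. For any nowhere-zero $p_1,\dots,p_r$ of degree at most $d$, there is a set $H$ with $|H|\le m$ such that
$$\Pr_x\big[\exists t:\ |p_t(x)|<\delta\,\|(p_t)_{x_H}\|\big]\le\varepsilon.$$

*Proof.* Fix one nowhere-zero polynomial $p$ with $\|p\|=1$, and any order of the variables. Let $\alpha_i=\operatorname{Inf}_i(p_{x_{<i}})/\|p_{x_{<i}}\|^2$. We claim that $\mathbb E\sum_i\alpha_i\lesssim1$.

Conditioning on $x_{<i}$ gives $\mathbb E[p^2\alpha_i]=\operatorname{Inf}_i(p)$. Hence $\mathbb E[p^2\sum_i\alpha_i]\le d$, and the event $\mathcal E=\{\sum_i\alpha_i\le2d\}$ satisfies $\mathbb E[p^21_{\mathcal E}]\ge1/2$. By Cauchy–Schwarz and (F1), $\Pr[\mathcal E]\ge9^{-d}/4$.

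Cut the sequence $(\alpha_i)$ into phases, ending a phase as soon as its sum exceeds $2d$. Each phase has sum at most $2d+1$. Whether a phase starts at $i$ is determined by $x_{<i}$. Applying the preceding bound to $p_{x_{<i}}$ shows that each phase is the last with conditional probability at least $9^{-d}/4$. This proves the claim.

Now order the variables greedily. Given the set $H$ chosen so far, add the variable $i$ that maximizes $\sum_t\mathbb E_ua_{t,i}(u)$, where $a_{t,i}$ is defined from $p_t$. By the claim, these maxima sum to $\lesssim r$. So we reach a set $H$ of size $\lesssim r/\gamma$ with $\mathbb Ea_{t,i}\le\gamma$ for all $t$ and all $i\notin H$.

Apply (1) to each normalized restriction, and then Lemma 6. The probability in the statement is $\lesssim r(\delta^{1/d}+\delta^{-4}\gamma^{1/5})$. Choose $\delta$, and then $\gamma$. ∎

In Gaussian space, the conclusion of Lemma 7 holds for nonzero $p_t$ with $m=0$, by (F3).

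## 5. Rounding block functions to polynomials

**Blocks.** We write $x=X_1+\dots+X_k$ with independent $X_j\in\mathbb R^n$.

- On the cube, first choose a uniformly random $h:[n]\to[k]$. Given $h$, the vector $X_j$ has uniform signs on $h^{-1}(j)$ and zeros elsewhere.
- In Gaussian space, $X_j\sim N(0,I/k)$. There is no $h$, and statements about most $h$ hold surely.

We generate $X_j$ as $z_j\omega_j$, where $\omega_j$ has the law of $X_j$ and $z_j$ is an independent uniform sign. By symmetry, $z_j$ is also independent of $X_j$. Write $z^S=\prod_{j\in S}z_j$.

Every $L^2$ function of $(X_1,\dots,X_k)$ splits orthogonally into parts of *multidegree* $(e_1,\dots,e_k)$, homogeneous of degree $e_j$ in $X_j$.

**(F7)** Let $F(x)$ be homogeneous of degree $e$. The squared norm of its part of multidegree $(e_j)$, averaged over $h$, is $\|F\|^2$ times the probability that $e$ random balls in $k$ bins give the counts $(e_j)$.

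On the cube this is immediate. In Gaussian space, replacing each $X_j$ by a $\rho_j$-correlated copy replaces $x$ by a $(\sum_j\rho_j/k)$-correlated copy $x'$. Compute $\mathbb EF(x)F(x')$ in both ways and compare coefficients in the $\rho_j$.

**Lemma 8.** Let $B,\Lambda\ge1$, let $k\ge\mathrm{poly}(B,\Lambda,1/\varepsilon)$, and let $f:\Omega\to\{\pm1\}$. With probability at least $0.99$ over $h$, the following holds for every $M$ and every $\mathbb R^M$-valued function
$$A=\sum_{S\in\mathcal S}z^S\psi_S(\omega_S)\quad\text{with }|\psi_S|^2\le w_S\text{ pointwise and }\sum_Sw_S\le B.$$
There is a random polynomial map $P:\Omega\to\mathbb R^M$, independent of $x$, such that:

- **(a)** If the $a$-th coordinate of $\psi_S$ vanishes whenever $|S|>e$, then $\deg P_a\le e$.
- **(b)** On the cube, if $A_a$ is $z_j$ times a $\pm1$-valued function of $\omega_j$, then $P_a$ is $\pm1$-valued.
- **(c)** Let $F=1[f=y]$ with $y=\pm1$. Let $\Gamma:\mathbb R^M\to[0,1]$ have derivatives of orders $1,2,3$ bounded by $\Lambda$ in operator norm. Then $|\mathbb E\,F(x)\Gamma(A)-\mathbb E\,F(x)\Gamma(P(x))|\le\varepsilon$.

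*Proof.* We choose an integer $D$ and a number $\tau\in(0,1)$ at the end. Put $f_0=f^{\le D}$, $f_1=f-f_0$ and $F_0=(1+yf_0)/2$.

Let $\xi_j=(z_j,X_j)$, and let $\tilde\xi_j=(\tilde z_j,\tilde X_j)$ be an independent copy. "Block $j$" now means the pair $(\xi_j,\tilde\xi_j)$. Let $E_j$ be the average over block $j$. Let $\Pi_j$ be the orthogonal projection, in that block, onto linear functions of $X_j$. Put $R_j=1-E_j-\Pi_j$. Write $G=G^{\rm lo}+G^{\rm hi}$, where $G^{\rm lo}$ is the sum of the Efron–Stein components of $G$ that involve at most $D$ blocks. Note that $\sum_j\|(1-E_j)f_0\|^2\le D$.

*The good event.* On the cube, let $i(j)$ be the variable of block $j$ with the largest influence on $f_0$, if the block is nonempty. Let $\iota_j$ be the sum of the influences on $f_0$ of the other variables of the block. Then
$$\iota_j^2\le\sum_{i\ne i'\in h^{-1}(j)}\operatorname{Inf}_i(f_0)\operatorname{Inf}_{i'}(f_0),$$
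so $\mathbb E_h\sum_j\iota_j^2\le D^2/k$. In Gaussian space, put $\iota_j=\|(1-E_j)f_0\|^2\le D/k$.

The expected number of colliding pairs among $D+1$ balls is at most $D^2/k$. So by (F7) and Markov's inequality, with probability at least $0.99$,
$$\|f_1^{\rm lo}\|^2+\sum_j\|R_jf_0\|^2+\max_j\iota_j^2\lesssim D^2/k.\tag{3}$$
Fix such an $h$. This event does not depend on $A$.

*Construction of $P$.* Put $I_j=\sum_{S\ni j}w_S$, so that $\sum_jI_j\le dB$. Call $j$ *heavy* if $I_j>\tau$, and *light* otherwise. There are at most $dB/\tau$ heavy blocks. For a function $\varphi$ of $\xi_j$, define
$$U_j\varphi=\begin{cases}\varphi(\tilde\xi_j)+(\Pi_j\varphi)(X_j)-(\Pi_j\varphi)(\tilde X_j),&j\text{ light},\\ \varphi(\xi_j'),&j\text{ heavy}.\end{cases}$$
Here $\xi'_j=\tilde\xi_j$, except that on the cube the coordinate $i(j)$ of $\tilde X_j$ is overwritten by $x_{i(j)}$.

Each $U_j$ fixes constants and is an $L^2$ isometry. For light $j$, this follows from the orthogonal decomposition $U_j\varphi=E_j\varphi+(\Pi_j\varphi)(X_j)+(R_j\varphi)(\tilde\xi_j)$. For fixed $\tilde\xi_j$, the function $U_j\varphi$ is affine in $X_j$ and does not involve $z_j$. For heavy $j$, this is because every function of one bit is affine.

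Let $A^*=U_1\cdots U_kA$, where $U_j$ acts in the variable $\xi_j$. Given $\tilde\xi$, the term of $A^*$ indexed by $S$ is a polynomial of degree at most $|S|$ in $X_1,\dots,X_k$. On the cube, each $X_j$ is a linear function of $x$. In Gaussian space, $X_j=x/k+Y_j$ with $(Y_j)_j$ independent of $x$. So $A^*=P(x)$ for a random polynomial map $P$ that is independent of $x$ and satisfies (a). In the situation of (b), we have $w_{\{j\}}\ge1$. Then $j$ is heavy, and $P_a=A_a(\xi'_j)=\pm1$.

We prove (c) in three steps.

*Step 1: replacing $F$ by $F_0$.* Let $A'$ be $A$ or $A^*$. Then $\|(1-E_j)A'\|^2\le I_j$, so $\|(1-E_j)\Gamma(A')\|^2\le\Lambda^2I_j$. Summing over $j$ gives $\|\Gamma(A')^{\rm hi}\|^2\le\Lambda^2dB/D$. By (3),
$$|\mathbb E(F-F_0)\Gamma(A')|\le\|f_1^{\rm lo}\|+\|\Gamma(A')^{\rm hi}\|\lesssim D/\sqrt k+\Lambda\sqrt{B/D}.\tag{4}$$

*Step 2: heavy blocks.* Applying all the heavy $U_j$ resamples some independent variables in the argument of $\Gamma(A)$, but not in that of $F_0$. In the expectation $\mathbb EF_0\Gamma(A)$, this has the same effect as averaging $F_0$ over those variables. The change is at most
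$$\Big(\sum_{j\text{ heavy}}\iota_j\Big)^{1/2}\lesssim\Big(\frac{BD}{\tau\sqrt k}\Big)^{1/2}.\tag{5}$$

*Step 3: light blocks.* Apply the light $U_j$ one at a time. Just before applying $U_j$, write the current function as $A_0+\Delta$, where $\Delta$ collects the terms with $S\ni j$. Put $\Delta'=U_j\Delta$.

We first bound moments. By (F1), $\Pi_i$ has norm at most $\sqrt5$ on vector-valued $L^6$, so every $U_i$ has norm at most $6$ there. At every stage, the term indexed by $S$ therefore has $L^6$ norm at most $6^d\sqrt{w_S}$. This term depends only on the blocks in $S$, and it changes sign when any one of them is negated. Negating blocks preserves the measure. So we may multiply the terms by $\epsilon^S$, for independent uniform signs $\epsilon_i$, without changing their joint law. Applying (F1) in $\epsilon$ and then Minkowski's inequality gives
$$\|\Delta\|_6,\ \|\Delta'\|_6\lesssim\sqrt{I_j}.$$

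Now expand $\Gamma(A_0+\Delta)-\Gamma(A_0+\Delta')$ to second order around $A_0$, multiply by $F_0$, and take expectations. Note that $A_0$ does not depend on block $j$.

- Given the other blocks, $\Delta-\Delta'=(R_j\Delta)(\xi_j)-(R_j\Delta)(\tilde\xi_j)$ is orthogonal to affine functions of $X_j$. So the linear terms contribute $\lesssim\Lambda\|R_jF_0\|\sqrt{I_j}$.
- Given the other blocks, $\Delta$ and $\Delta'$ have the same matrix of second moments, since $U_j$ is an isometry. So the quadratic terms contribute $\lesssim\Lambda\|(1-E_j)F_0\|\,I_j$.
- The remainders contribute $\lesssim\Lambda\|F_0\|\,(\|\Delta\|_6^3+\|\Delta'\|_6^3)\lesssim\Lambda I_j^{3/2}$.

Sum over light $j$, using Cauchy–Schwarz, (3) and $I_j\le\tau$. The total change is
$$\lesssim\Lambda\big(D\sqrt{B/k}+\sqrt{D\tau B}+B\sqrt\tau\big).\tag{6}$$

Choose $D$, then $1/\tau$, then $k$ polynomially large. The errors (4), (5) and (6) then total at most $\varepsilon$. ∎

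## 6. Proof of Theorem 1

Let $\mathrm{agr}=1-\operatorname{dist}(f,\mathcal C)$. We build a payoff whose value is within $O_d(\varepsilon)$ of $\mathrm{agr}$, and estimate that value by Proposition 4. Rescaling $\varepsilon$ then gives the theorem.

Take $m$ and $\delta<1$ from Lemma 7, with $m=0$ in Gaussian space.

### Coefficient systems

We use indices $a=(t,e,s)\in[r]\times\{0,\dots,d\}\times[(m+1)^d]$. Write $e(a)=e$, and let $N$ be the number of indices. For $Q\in\mathbb R^N$, let $Q_t$ be the subvector with first index $t$.

A *coefficient system* $c$ consists of polynomials $c_a$ on $\{\pm1\}^m$, with $\deg c_a\le d-e(a)$, such that $c_t(u)\ne0$ for all $t$ and $u$. Put $\hat c_t(u)=c_t(u)/|c_t(u)|$.

Let $\kappa=\varepsilon\delta/(r\sqrt N)$. We claim that there is a family $\mathcal N$ of systems, with $\log|\mathcal N|\le\mathrm{poly}(r,1/\varepsilon)$, such that every system $c$ has some $c'\in\mathcal N$ with
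$$|\hat c_t(u)-\hat c'_t(u)|\le\kappa\quad\text{for all }t,u.\tag{7}$$

Put $K=\lceil\sqrt N/\kappa\rceil$. Classify systems by the signs of the linear forms $Kc_a(u)-ic_{a'}(u)$, over all $a,a',u$ and all integers $|i|\le K$. There are at most $2^mN^2(2K+1)$ forms, on a space of dimension at most $N^2$. So (F6) gives the required bound on the number of classes.

For each $t$ and $u$, the class determines a coordinate of $c_t(u)$ of largest magnitude and its sign. It also determines the ratios of the other coordinates to that one, within $1/K$. Hence it determines $\hat c_t(u)$ within $\sqrt N/K\le\kappa$. Let $\mathcal N$ contain one system from each class.

### The payoff

Fix a smooth $\theta:\mathbb R\to[0,1]$ that is $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$. For $\Phi\in\mathfrak F$, a system $c$, a sign $y$, and $(\chi,Q)\in\mathbb R^m\times\mathbb R^N$, put
$$\Gamma_y^{\Phi,c}(\chi,Q)=\sum_{u\in\{\pm1\}^m}\ \sum_{s\in\Phi^{-1}(y)}\ \prod_{i=1}^m\theta(u_i\chi_i)\prod_{t=1}^r\theta\!\left(\frac{s_t\langle\hat c_t(u),Q_t\rangle}{\delta}\right).$$
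At any point, at most one summand has all its arguments positive. The others vanish together with all their derivatives. So $\Gamma_y^{\Phi,c}$ takes values in $[0,1]$, and its first three derivatives are bounded by some $\Lambda=O((m+r)^3/\delta^3)$.

Put $\lambda=\Lambda\sqrt N/\varepsilon$ and $B=\lambda^2N+m$. Choose $k\ge\Lambda^2N/\varepsilon^2$ polynomially large, as required by Lemma 8. Put $\zeta=(k+1)^{-d}$.

A *template* consists of:

- a function $\Phi\in\mathfrak F$ and a system $c\in\mathcal N$;
- blocks $j_1,\dots,j_m\in[k]$;
- budgets $w_S\in\zeta^2\mathbb Z_{\ge0}$ with $\sum_Sw_S\le B$.

A vector $v=(\chi,Q)\in\zeta\mathbb Z^{m+N}$ is *admissible for $S$* if:

- $|v|^2\le w_S$;
- $\chi_i=\pm1$ when $S=\{j_i\}$, and $\chi_i=0$ otherwise;
- $Q_a=0$ unless $|S|=e(a)$.

We allow only templates for which every $S$ has an admissible vector.

A label is a template together with a vector in $\zeta\mathbb Z^{m+N}$ of squared length at most $B$. It has $b=\mathrm{poly}(r,\log|\mathfrak F|,1/\varepsilon)$ bits. Given labels $T=(T_S)$, use the template of $T_\emptyset$ and ignore the other templates. Let $v_S$ be the vector of $T_S$ if it is admissible, and a fixed admissible vector otherwise. Define
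$$\Psi(\omega,T)=\mathbb E_z\ \Gamma^{\Phi,c}_{f(\sum_jz_j\omega_j)}\Big(\sum_Sz^Sv_S\Big).\tag{8}$$

### The value is not too large

Let $h$ be good for Lemma 8. Any labeling $\psi$ gives one fixed template, because $\psi_\emptyset$ is a constant. It also gives a function $A$ as in that lemma. By part (c) for both values of $y$, the value of $\psi$ is at most $\mathbb E\,\Gamma^{\Phi,c}_{f(x)}(P(x))+2\varepsilon$.

Consider any realization $P=(\chi,Q)$. By (a) and (b), each $\chi_i$ is $\pm1$-valued of degree at most $1$, and $\deg Q_a\le e(a)$. Hence
$$p_t(x)=\langle c_t(\chi(x)),Q_t(x)\rangle$$
has degree at most $d$. If $\Gamma^{\Phi,c}_{f(x)}(P(x))>0$, then $\Phi(\operatorname{sgn}p_1(x),\dots,\operatorname{sgn}p_r(x))=f(x)$. Therefore $\mathrm{val}\le\mathrm{agr}+2\varepsilon$.

### The value is not too small

Take $\Phi$ and $p_1,\dots,p_r$ with agreement at least $\mathrm{agr}-\varepsilon$. We may assume that each $p_t$ is nonzero. On the cube we may assume it is nowhere zero, by adding a small positive constant. Take $H$ from Lemma 7. Let $\chi(x)$ list $m$ coordinates of $x$ that include those in $H$, with repetitions allowed.

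For each $t$ and $e$, the degree-$e$ homogeneous parts of the restrictions $(p_t)_{x_H}$ span a space of dimension at most $(m+1)^d$. Let the $Q_{(t,e,s)}$ be an orthonormal basis of this space, padded with zeros. Let $c_a$ be the inner product of $(p_t)_{x_H}$ with $Q_a$, regarded as a function on $\{\pm1\}^m$ that ignores the extra coordinates. Then $c$ is a coefficient system, and
$$p_t=\langle c_t(\chi),Q_t\rangle,\qquad|c_t(\chi)|=\|(p_t)_{x_H}\|.$$
Lemma 7 gives $\mathbb E\,\Gamma^{\Phi,c}_{f(x)}(\chi,Q)\ge\mathrm{agr}-2\varepsilon$. Replacing $c$ by the system $c'\in\mathcal N$ from (7) costs $O(\kappa\delta^{-1}\sum_t\mathbb E|Q_t|)=O(\varepsilon)$.

It remains to approximate $(\chi,Q)$ by a labeling. Each $\chi_i$ is exactly $z_{j_i}$ times a coordinate of $\omega_{j_i}$, where $j_i$ is its block.

For $|S|=e(a)$, consider the part of $Q_a$ whose multidegree is the indicator vector of $S$. It is linear in each $X_j$ with $j\in S$, so it equals $z^S\psi^*_{S,a}(\omega_S)$ for a polynomial $\psi^*_{S,a}$. Put $\psi^*_{S,a}=0$ when $|S|\ne e(a)$. By (F7) and Markov's inequality, with probability at least $0.99$ over $h$,
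$$\Big\|Q-\sum_Sz^S\psi_S^*\Big\|^2\lesssim N/k.$$

Put $\sigma_S=\|\psi_S^*\|$, so that $\sum_S\sigma_S^2\le N$. Replace $\psi^*_S$ by zero wherever $|\psi_S^*|>\lambda\sigma_S$. By (F1), this has squared $L^2$ error at most $9^d\sigma_S^2/\lambda^2$. Then round each coordinate toward zero, to a multiple of $\zeta$. The $z^S$ are orthogonal, so the total squared error of these changes is
$$\lesssim N/\lambda^2+N|\mathcal S|\zeta^2\lesssim N/\lambda^2+N/k.$$

Let $\psi_S$ be the resulting vector, including the $\chi$-coordinates, and put $w_S=\max|\psi_S|^2$. Then $\sum_Sw_S\le\lambda^2N+m=B$, and all values of $\psi_S$ are admissible. Since $\Gamma$ is $\Lambda$-Lipschitz, the loss in payoff is $\lesssim\Lambda\sqrt{N/k+N/\lambda^2}\lesssim\varepsilon$. Hence $\mathrm{val}\ge\mathrm{agr}-O_d(\varepsilon)$.

### The algorithm

1. Draw $h$, on the cube. Draw the samples $\omega_{j,l}$, with $L$ given by Proposition 4 for $\eta=\varepsilon/100$.
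2. Draw $O(b(kL+1)^d/\varepsilon^2)$ independent uniform pairs $(l,z)\in[L]^k\times\{\pm1\}^k$. For each pair, query $f(\sum_jz_j\omega_{j,l_j})$.
3. For every table, average the integrand of (8) over these pairs. Output one minus the largest average.

There are at most $2^{b(kL+1)^d}$ tables. By Hoeffding's inequality and a union bound, the largest average is within $\varepsilon$ of $\mathrm{val}_L$ with probability at least $0.99$. By Proposition 4, $|\mathrm{val}_L-\mathrm{val}|\le\varepsilon$ with probability at least $0.99$. Together with the two events for $h$, the output is $\operatorname{dist}(f,\mathcal C)\pm O_d(\varepsilon)$ with probability at least $0.96$.

The parameters were chosen in the order $(m,\delta)$, $(N,\Lambda,\mathcal N)$, $B$, $k$, $b$, $L$. None depends on $n$, and the number of queries is $\mathrm{poly}(r,\log|\mathfrak F|,1/\varepsilon)$. ∎

## 7. Proof of Corollary 2

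Write the unknown distribution as the law of $\mu+Mx$, where $x$ is a standard Gaussian and $M$ has full column rank. Put $f'(x)=f(\mu+Mx)$. Affine maps preserve degree, so the distance we want is $\operatorname{dist}(f',\mathcal C)$.

The average of $1/\beta$ samples is $\mu+\sqrt\beta Ms$ for a standard Gaussian $s$. Scaled differences of fresh samples have the law of $M\omega_{j,l}$. All queries in Section 6 are linear combinations of the $\omega_{j,l}$. So we can run that algorithm on
$$f'_s(x)=f'\big(\sqrt\beta\,s+\sqrt{1-\beta}\,x\big)$$
without knowing $\mu$ or $M$.

Let $T_\rho$ be the Gaussian noise operator. By (F5) and a union bound, every $g\in\mathcal C$ satisfies
$$|\mathbb E\,g\,(f'_s-f')|\lesssim r(1-\rho)^{1/3}+\|T_\rho(f'_s-f')\|.$$
Let $W_e$ be the squared norm of the degree-$e$ part of $f'$. Expanding in Hermite polynomials of $(s,x)$ gives
$$\mathbb E_s\|T_\rho(f_s'-f')\|^2=\sum_eW_e\Big[\big(\beta+(1-\beta)\rho^2\big)^e+\rho^{2e}-2\rho^{2e}(1-\beta)^{e/2}\Big].$$
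For $\beta\le1/2$, the bound $ey^{e-1}\le1/(1-y)$ for $0\le y<1$ shows that each bracket is $O(\beta/(1-\rho))$.

Take $1-\rho=(\varepsilon/r)^3$ and $\beta\approx\varepsilon^2(1-\rho)$. With probability at least $0.99$, the distances of $f'_s$ and $f'$ from $\mathcal C$ then differ by $O_d(\varepsilon)$. ∎

## 8. Proof of Theorem 3

A *random $K$-minor* is the following random map $\pi:\{\pm1\}^K\to\Omega$.

- On the cube, $\pi(z)_i=\sigma_iz_{h(i)}$, with uniform $\sigma\in\{\pm1\}^n$ and $h:[n]\to[K]$.
- In Gaussian space, $\pi(z)=\sum_jz_j\omega_j$, with independent $\omega_j\sim N(0,I/K)$.

If $f$ is a degree-$d$ PTF, then so is $f\circ\pi$. We prove a robust converse.

**Proposition 9.** For every $\varepsilon$ there are $K,1/\eta\le\mathrm{poly}(1/\varepsilon)$ such that $\mathbb E_\pi\operatorname{dist}(f\circ\pi,\mathrm{PTF}_d)\le\eta$ implies $\operatorname{dist}(f,\mathrm{PTF}_d)\lesssim\varepsilon$.

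This implies Theorem 3 after rescaling $\varepsilon$. The tester draws $\pi$, queries $f\circ\pi$ at $O(K(K+1)^d/\eta)$ random points, and rejects if no degree-$d$ PTF fits the answers. If $f$ is far, then $f\circ\pi$ is $\eta/2$-far with probability at least $\eta/2$. By (F6) there are $2^{O(K(K+1)^d)}$ PTFs on $K$ variables, so in that case the sample rules out all of them with probability at least $1/2$. Repeat $O(1/\eta)$ times.

We prove Proposition 9 first on the cube. For $T\subseteq[n]$, let $\mathrm{odd}(T)$ be the set of bins that receive an odd number of elements of $T$. Then $x^T\circ\pi=\sigma^Tz^{\mathrm{odd}(T)}$. For every $D$,
$$\Pr\big[|\mathrm{odd}(T)|\le D\text{ and }|\mathrm{odd}(T)|<|T|\big]\le(D+1)^2/K.\tag{9}$$
To see this, insert the elements of $T$ one at a time. The number of odd bins changes by $\pm1$ at each step. On the event in (9) there is a last decreasing step. It is among the final $D+1$ steps, and it starts from at most $D+1$ odd bins.

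The parameters $\delta,\gamma,\alpha,D,\tau,K,\eta$ will be chosen in this order.

### Step 1: the influential variables

By (9) and (F5), whenever $(D+1)^2\le K/2$,
$$\|f^{>D}\|^2\le2\,\mathbb E_\pi\|(f\circ\pi)^{>D}\|^2\lesssim D^{-1/3}+\eta.\tag{10}$$
Let $H=\{i:\operatorname{Inf}_i(f^{\le D})\ge\tau\}$ and $m=|H|\le D/\tau$. If $W$ is disjoint from $H$ and $E_W$ averages over the variables in $W$, then
$$\|f-E_Wf\|^2\lesssim|W|\tau+D^{-1/3}+\eta.\tag{11}$$

Write $x=(u,y)$ with $u=x_H$. Assume $K\ge2m^2$, and condition on $h$ being injective on $H$, an event of probability at least $1/2$. Move each other variable that lies in a bin of $h(H)$ to a random one of the remaining $K-m$ bins.

The point $\pi(z)$ is uniform. The move flips a set of its coordinates that is independent of the point and contains each coordinate with probability at most $m/K$. So, for any $D'$, the value of $f$ changes with probability at most $D'm/K+\|f^{>D'}\|^2$. Take $D'=\lfloor\sqrt K/2\rfloor$ and use (10).

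From now on, $\pi$ denotes a random $(K-m)$-minor of the $y$-variables alone. We have shown that there are nowhere-zero polynomials $q^\pi(u,z)$ of degree at most $d$ whose errors
$$b(u,\pi)=\Pr_z[f(u,\pi z)\ne\operatorname{sgn}q^\pi(u,z)]$$
have mean $\eta'\lesssim\eta+(m+1)K^{-1/6}$. The set $\mathcal G=\{u:\mathbb E_\pi b(u,\pi)\le\eta'/\varepsilon\}$ has measure at least $1-\varepsilon$.

### Step 2: duality

**Claim.** If $K,1/\eta\ge\mathrm{poly}(m,1/\alpha,1/\varepsilon)$, there is a polynomial $p$ of degree at most $d$ such that
$$p_u\ne0\quad\text{and}\quad\mathbb E_y(f_up_u)_-\le\alpha\|p_u\|\qquad\text{for all }u\in\mathcal G.\tag{12}$$

*Proof.* Consider the linear functionals $p\mapsto\langle wf_u,p_u\rangle$, where $u\in\mathcal G$ and $w(y)\in[\alpha,1]$. Their convex hull is compact. If it misses zero, some $p$ makes them all positive. Taking $w=\alpha$ where $f_up_u>0$ and $w=1$ elsewhere gives (12).

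Otherwise there are a probability vector $(\lambda_u)_{u\in\mathcal G}$ and functions $v_u=w_uf_u$, with $\alpha\le w_u\le1$, such that
$$\sum_u\lambda_u\langle v_u,p_u\rangle=0\quad\text{whenever }\deg p\le d.\tag{13}$$
We derive a contradiction.

Fix $\pi$ and put $q=q^\pi$. Expand $v_u\circ\pi=\sum_T\hat v_u(T)\sigma^Tz^{\mathrm{odd}(T)}$. In $\langle v_u\circ\pi,q_u\rangle$, the sets $T$ with $|\mathrm{odd}(T)|=|T|$ contribute $\langle v_u,p_u\rangle$, where
$$p(u,y)=\sum_{T:\ |\mathrm{odd}(T)|=|T|\le d}\sigma^T\,\widehat{q_u}(\mathrm{odd}(T))\,y^T.$$
This polynomial has total degree at most $d$, so these contributions cancel by (13).

The other relevant sets $T$ are those in the event of (9) with $D=d$. Let $\varrho_u$ be the corresponding part of $v_u\circ\pi$. Then $\mathbb E_\pi\|\varrho_u\|^2\lesssim1/K$.

On the other hand, (F1) and Cauchy–Schwarz give $\langle v_u\circ\pi,q_u\rangle\ge(\alpha3^{-d}-2\sqrt{b(u,\pi)})\|q_u\|$. Therefore
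$$\alpha3^{-d}\sum_u\lambda_u\|q_u\|\le\sum_u\lambda_u\|q_u\|\big(\|\varrho_u\|+2\sqrt{b(u,\pi)}\big).\tag{14}$$

The norms $\|q_u\|$ may have very different sizes, so we bound their shares of the sum. The vectors $(\lambda_ua(u))_u$ with $\deg a\le d$ form a subspace of $\ell_1(\mathcal G)$ of dimension at most $(m+1)^d$. By Auerbach's lemma, it has a basis of unit vectors $\beta_i$ in which every vector has coefficients bounded by its norm. Put $s_u=\sum_i|\beta_i(u)|$. Then $\sum_us_u\le(m+1)^d$, and
$$\lambda_u|a(u)|\le s_u\sum_{u'}\lambda_{u'}|a(u')|.$$
Apply this to $a(u)=\langle G,q_u\rangle$, for a standard Gaussian vector $G$, and average over $G$. This gives $\lambda_u\|q_u\|\le s_u\sum_{u'}\lambda_{u'}\|q_{u'}\|$.

So (14) implies $\alpha3^{-d}\le\sum_us_u(\|\varrho_u\|+2\sqrt{b(u,\pi)})$. The $s_u$ do not depend on $\pi$. Averaging over $\pi$ gives
$$\alpha\lesssim(m+1)^d\big(K^{-1/2}+\sqrt{\eta'/\varepsilon}\big).$$
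This is false when $K$ and $1/\eta$ are polynomially large. ∎

### Step 3: from small loss to small error

The polynomial $p$ from (12) could still have the wrong sign on a large set where it is tiny. We repair this by averaging out a few variables.

Define $a_i(u)$ from $p$ and $H$ as in Section 4. Let $W=\{i\notin H:\mathbb Ea_i>\gamma\}$, so that $|W|\le d/\gamma$. We show that $f$ is close to the degree-$d$ PTF $\operatorname{sgn}E_Wp$.

For the analysis, rescale each $p_u$ with $u\in\mathcal G$ to have norm $1$. This changes neither $a_i(u)$ nor the sign of $E_Wp$. Write $y=(w,y')$ with $w=x_W$, and put $s(u,y')=(E_Wp^2)^{1/2}$.

Fix $u\in\mathcal G$ and write $p_u=\sum_{A\subseteq W}w^Ar_A(y')$. Put $r_G=\sum_AG_Ar_A$, with independent standard Gaussians $G_A$. Given $y'$, we have $r_G\sim N(0,s^2)$. So $\Pr[s\le\delta]\le2\Pr[|r_G|\le\delta]$. By (F1), $\mathbb E_G\operatorname{Inf}_i(r_G)^2\le9a_i(u)^2$.

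Apply (F4) to $r_G$ for each $G$. Then apply (F3) to $r_G$, regarded as a polynomial of norm $1$ and degree at most $d+1$ in $(G,y')$. Averaging over $u$ and using Lemma 6 gives
$$\Pr[u\in\mathcal G,\ s\le\delta]\lesssim\delta^{1/(d+1)}+\delta^{-4}\gamma^{1/5}.$$
Choose $\delta$ and then $\gamma$ so that this probability is at most $\varepsilon$.

Put $\alpha=\varepsilon\delta$, $D=\lceil\alpha^{-6}\rceil$ and $\tau=\gamma\alpha^2$. Then choose $K$ and $\eta\le\alpha^2$ as Steps 1 and 2 require, using $m\le D/\tau$.

Let $f'=\operatorname{sgn}E_Wf$. By (11), $\Pr[f\ne f']\le\|f-E_Wf\|^2\lesssim\alpha^2$. By (12) and Cauchy–Schwarz, $\mathbb E[1_{\mathcal G}(f'p)_-]\lesssim\alpha$. Since $f'$ does not depend on $w$, (F1) gives
$$f'\cdot E_Wp=E_W|p|-2E_W(f'p)_-\ge3^{-d}s-2E_W(f'p)_-.$$
By Markov's inequality, the right side is positive except with probability $\lesssim\varepsilon+\alpha/\delta\lesssim\varepsilon$. This proves Proposition 9 on the cube.

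### Gaussian space

Only Step 2 is needed, with $H=\emptyset$. The set of functionals is compact by weak compactness of $\{w:\alpha\le w\le1\}$ in $L^2$.

Suppose that some $v=wf$ is orthogonal to all polynomials of degree at most $d$. In $v(\sum_jz_j\omega_j)$, the part of multidegree $(e_j)$ depends on $z$ through the factor $\prod_jz_j^{e_j}$. So (F7) and (9) give $\mathbb E_\pi\|(v\circ\pi)^{\le d}\|^2\le(d+1)^2/K$. As in (14), this forces $\alpha\lesssim K^{-1/2}+\sqrt\eta$, which is false for suitable $K$ and $\eta$.

Hence some $p$ with $\|p\|=1$ has $\mathbb E(fp)_-\le\alpha$. By (F3), $\Pr[f\ne\operatorname{sgn}p]\lesssim\delta^{1/d}+\alpha/\delta$. Take $\delta=\varepsilon^d$ and $\alpha=\varepsilon\delta$. ∎

## References

- [ABFKY] V. Arora, A. Bhattacharyya, N. Fleming, E. Kelman, Y. Yoshida. Low degree testing over the reals. SODA 2023; arXiv:2204.08404.
- [AFKK] N. Alon, W. Fernandez de la Vega, R. Kannan, M. Karpinski. Random sampling and approximation of MAX-CSPs. *J. Comput. Syst. Sci.*, 2003.
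- [BSS] M. Bafna, S. Srinivasan, M. Sudan. Local decoding and testing of polynomials over grids. *Random Structures & Algorithms*, 2020.
- [CFHS] X. Chen, R. Ferreira Pinto Jr., N. Harms, R. Servedio. Distribution-robust halfspace testing. arXiv:2611.27062.
- [CP] X. Chen, S. Patel. Distribution-free testing for halfspaces (almost) requires PAC learning. SODA 2022.
- [CS] G. Carenini, C. Seth. Testing implies distance estimation with polynomial loss. arXiv:2611.04276.
- [CW] A. Carbery, J. Wright. Distributional and $L^q$ norm inequalities for polynomials over convex bodies in $\mathbb R^n$. *Math. Res. Lett.*, 2001.
- [DK] I. Diakonikolas, D. Kane. Degree-$d$ Chow parameters robustly determine degree-$d$ PTFs (and algorithmic applications). STOC 2019; arXiv:1811.03491.
- [DMN] A. De, E. Mossel, J. Neeman. Robust testing of low-dimensional functions. STOC 2021; arXiv:2004.11642.
- [DSTW] I. Diakonikolas, R. Servedio, L.-Y. Tan, A. Wan. A regularity lemma, and low-weight approximators, for low-degree polynomial threshold functions. CCC 2010; arXiv:0909.4727.
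- [FY] N. Fleming, Y. Yoshida. Distribution-free testing of linear functions on $\mathbb R^n$. ITCS 2020.
- [GKR] B. Ghazi, P. Kamath, P. Raghavendra. Dimension reduction for polynomials over Gaussian space and applications. CCC 2018.
- [K11] D. Kane. The Gaussian surface area and noise sensitivity of degree-$d$ polynomial threshold functions. *Computational Complexity*, 2011.
- [K14] D. Kane. The correct exponent for the Gotsman–Linial conjecture. *Computational Complexity*, 2014.
- [KM] M. Karpinski, R. Markó. Explicit bounds for nondeterministically testable hypergraph parameters. arXiv:1509.03046.
- [MOO] E. Mossel, R. O'Donnell, K. Oleszkiewicz. Noise stability of functions with low influences: invariance and optimality. *Ann. of Math.*, 2010.
- [MORS] K. Matulef, R. O'Donnell, R. Rubinfeld, R. Servedio. Testing halfspaces. *SIAM J. Comput.*, 2010.
- [O] R. O'Donnell. *Analysis of Boolean Functions*, Chapters 9–11. Cambridge University Press, 2014.
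- [RT] P. Raghavendra, N. Tan. Approximating CSPs with global cardinality constraints using SDP hierarchies. SODA 2012.
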